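\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{assump}[thm]{Assumption}
\theoremstyle{definition}
\newtheorem{note}[thm]{Note}
\newtheorem{rk}[thm]{Remark}
\newtheorem{fact}[thm]{Fact}
\numberwithin{equation}{section}

\newcommand{\bF}{\mathbb F}
\newcommand{\bR}{\mathbb R}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\cH}{\mathcal H}
\newcommand{\Fix}{\operatorname{Fix}}
\newcommand{\pt}{\mathrm{pt}}

\title[The Conley conjecture for blown-up ruled surfaces]{The Conley conjecture for blown-up ruled surfaces via the universal local system}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $M$ be obtained from a symplectic $S^2$-bundle over a surface of positive genus by any number of blow-ups of any size. We prove that every Hamiltonian diffeomorphism of $M$, degenerate or not, has infinitely many periodic points. Hence a uniruled symplectic four-manifold can violate the Conley conjecture only if it is rational.

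Following an idea of Kartal, we compare Floer homology twisted by a universal local system with geometric deformations. If there are only finitely many periodic points, this shows that a ball of fixed radius has large spectral invariants in a whole tower of finite covers. After a blow-up, such balls cannot be displaced. We bound their spectral invariants instead by transplanting three copies into a rational surface, where we count holomorphic sections.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Motivation}
A closed symplectic manifold satisfies the \textbf{Conley conjecture} if each of its Hamiltonian diffeomorphisms has infinitely many periodic points. Salamon and Zehnder \cite{SZ} proved this for weakly non-degenerate maps of symplectically aspherical manifolds. Degenerate maps required new methods, found by Franks and Handel \cite{FH} for surfaces of positive genus, by Hingston \cite{Hi} for tori, and by Ginzburg \cite{Gi} for all symplectically aspherical manifolds. The most general criterion we know in the literature is due to Ginzburg and G\"urel \cite{GG19}: the conjecture holds unless $\omega$ and $c_1$ are both positive on some spherical class.

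This criterion never applies to a uniruled manifold, and an irrational rotation of $S^2$ shows that the conjecture can then fail. On the other hand, the standard counterexamples come from torus actions with isolated fixed points \cite{GG15}, and these live on simply connected manifolds. The purpose of this article is to decide the conjecture for all uniruled four-manifolds that are not simply connected.

The other available results do not reach these manifolds. The theorems of Shelukhin \cite{Sh} and Atallah--Lou \cite{AL} on the Hofer--Zehnder conjecture require semisimple quantum homology, whereas the fiber class of our manifolds has quantum square zero. Bai, Shelukhin, Wilkins and Xu \cite{BSWX} recently showed that pseudo-rotations force uniruledness. They also obtain infinitely many periodic points from a symplectically degenerate maximum, or from an orbit in a non-torsion homology class, but a given map need have neither. Finally, \cite{GG09} treats generic maps on manifolds with odd homology.

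\subsection{Periodic points on irrational ruled four-manifolds}
Call a closed connected symplectic four-manifold \textbf{irrational ruled} if $b_1>0$ and it contains an embedded symplectic sphere of square zero. By \cite{Mc90}, these are the blow-ups of symplectic $S^2$-bundles over surfaces of positive genus. Let $\Fix(\phi)$ be the set of fixed points of a Hamiltonian diffeomorphism $\phi$ whose orbits are contractible.

\begin{thm}\label{thm:main}
Let $\phi$ be a Hamiltonian diffeomorphism of an irrational ruled four-manifold $M$. Then $\bigcup_j\Fix(\phi^{p^j})$ is infinite for every odd prime $p$. The same holds for Hamiltonian diffeomorphisms of $M\times N$, for every closed connected symplectic manifold $N$ such that $M\times N$ is semipositive.
\end{thm}

There is no condition on the symplectic form of $M$ or on the fixed points. A uniruled four-manifold is either rational or irrational ruled \cite{Mc92,We}, so we obtain:

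\begin{cor}
A uniruled symplectic four-manifold that carries a Hamiltonian diffeomorphism with finitely many periodic points is rational.
\end{cor}

\subsection{The universal local system and localization}
Our starting point is the method of Kartal \cite{Ka}, which has three steps. He collects all twists of a Fukaya category by rank one local systems into one family, whose structure constants are finite sums. He shows that, near the identity, this algebraic twist is realized by a geometric deformation. A composition law then carries the comparison to all scales.

We apply these steps to the iterates of a Hamiltonian diffeomorphism. The family is Floer homology with coefficients in a group ring, and finiteness means compact support in a covering space. The deformation is the flow of a function on the cover, in place of a closed $1$-form on $M$. The composition law is the $p$-th power map in characteristic $p$.

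Fix an odd prime $p$, and take quantum homology $QH(M)$ over the Novikov field with coefficients in $\bF_p$. Fix a Riemannian metric on $M$. Call a cover $M'\to M$ \textbf{tame} if it is connected, regular, and of finite degree prime to $p$. A prime will denote pull-back to such a cover, and $c$ denotes spectral invariants.

\begin{assump}\label{assump}
$M$ is closed, connected and semipositive, and it has a Hamiltonian diffeomorphism $\phi$ for which $\bigcup_j\Fix(\phi^{p^j})$ is finite.
\end{assump}

\begin{thm}[Main abstract theorem]\label{thm:abstract}
Suppose Assumption \ref{assump} holds. Let $e\in QH(M)$ be a non-zero even idempotent, and let $0<\theta<1$. Then there is $R>0$ such that
\[
c(e',G)\geq \theta E
\]
for every tame cover $M'$, every $E>0$, and every smooth $G:M'\to[0,\infty)$ that is at least $E$ on some ball of radius $R$.
\end{thm}

\subsection{Spectral invariants of bounded subsets of covers}
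Theorem \ref{thm:abstract} gives a contradiction whenever large balls can be displaced in suitable covers. A single blow-up destroys this property. A large ball then contains an exceptional sphere, and cannot be displaced even smoothly. The second half of the paper replaces displacement by a curve count.

\begin{thm}\label{thm:light}
Let $M$ be an irrational ruled four-manifold. There is a non-zero even idempotent $e\in QH(M)$ with the following property. For every $R>0$ there are a tame cover $M'$, a number $E>0$, and a smooth $G:M'\to[0,E]$, equal to $E$ on a ball of radius $R$, such that $c(e',G)<\frac{19}{20}E$.
\end{thm}

The curves that prove this bound are spheres transverse to the ruling, and $M'$ contains none. We therefore cut out a domain containing the ball and glue three copies of it into a rational surface. A long collar ensures that the relevant spectral invariant does not increase.

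\subsection{Future work}
We do not treat four-manifolds that are not uniruled, and we do not determine which rational surfaces violate the conjecture. Semipositivity is used only for the foundations of Floer theory. We expect that \cite{BX} allows one to remove it, but we have not checked this.

\subsection{Outline of the paper}
Section \ref{sec:background} collects the Floer theory we need. In Section \ref{sec:localization} we prove Theorem \ref{thm:abstract}. In Section \ref{sec:ruled} we construct the idempotent, the collars and the rational surfaces. Section \ref{sec:transplant} contains the proofs of Theorems \ref{thm:light} and \ref{thm:main}. A diameter estimate for Floer cylinders is deferred to Appendix \ref{sec:appendix}.

\section{Background on filtered Floer homology}\label{sec:background}

Let $\bF=\bF_p$ and $\Lambda=\bF((T^\bR))$, with valuation ring $\Lambda_0$. In this section $M$ is closed, connected and semipositive; so are its finite covers. We use the Floer theory of \cite{HS,PSS,MS}, with a generic compatible almost complex structure $J$ and generic Hamiltonian perturbations.

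\subsection{Reminders on action windows and spectral invariants}
The ring $QH(M)=H_*(M;\Lambda)$ is $\bZ/2$-graded, with unit $1=[M]$. The intersection pairing $\langle\alpha,\beta\rangle$ is the coefficient of $\pt$ in the quantum product $\alpha\beta$. For $\lambda\in\Lambda$ let $\nu(\lambda)=-\operatorname{val}_T(\lambda)$, and let $\nu(\alpha)$ be the maximum of $\nu$ over the coefficients of $\alpha$.

For non-degenerate $K$, the complex $CF(K)$ is generated by contractible orbits and is filtered by the action $\int K\,dt-\int\omega$. The differential lowers action, and $T^a$ lowers it by $a$. For an arbitrary Hamiltonian $H$ set, as in \cite{He},
\[
HF^{[a,b)}(H)=\varinjlim_{K>H}H_*\big(CF^{<b}(K)/CF^{<a}(K)\big),\qquad \cH_E(H)=HF^{[-E,0)}(H).
\]
The limit runs over non-degenerate $K$ decreasing to $H$, along monotone continuation maps. We write $HF^{<b}$ when $a=-\infty$. These groups have the usual long exact sequences, and there are reduction maps $\cH_E\to\cH_{E_1}$ for $E_1\le E$. The group $HF^{<b}(0)$ is the subgroup $\{\nu<b\}$ of $QH(M)$.

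The spectral invariant $c(\alpha,H)$ is the infimum of those $b$ for which $\alpha$ comes from $HF^{<b}(H)$. We use the following properties \cite{EP03,MS,Us}, where $G,G_1,G_2$ are autonomous:
\begin{gather}
c(\lambda\alpha,H)=c(\alpha,H)+\nu(\lambda),\qquad c(\alpha+\beta,H)\le\max\{c(\alpha,H),c(\beta,H)\},\notag\\
\nu(\alpha)+\min G\le c(\alpha,G)\le\nu(\alpha)+\max G,\label{eq:bounds}\\
c(\alpha\beta,G_1+G_2)\le c(\alpha,G_1)+c(\beta,G_2)\quad\text{if }\{G_1,G_2\}=0,\label{eq:triangle}\\
c(\alpha,G)=-\inf\{c(\beta,-G):\langle\alpha,\beta\rangle=1\}.\label{eq:duality}
\end{gather}

\subsection{Reminders on products}
After reparametrizing time, we write $HK$ for the concatenation of two Hamiltonians, $H^k$ for an iterate and $H^{-1}$ for the reverse. The pair of pants gives associative products
\[
\cH_E(H)\otimes\cH_E(K)\to\cH_E(HK),\qquad 0<E\le\infty.
\]
They are compatible with reductions, with continuation maps and with the quantum product. In particular, $k\mapsto c(e,H^k)$ is subadditive for an idempotent $e$. We need the crossed algebra identities of Turaev \cite{Tu}; see \cite{Kr} for their unfiltered version in the Floer theory of iterates.

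\begin{lem}\label{lem:crossed}
There are maps $\gamma_H:\cH_E(K)\to\cH_E(HKH^{-1})$, compatible with reductions, such that $xy=\gamma_H(y)x$ for even $x\in\cH_E(H)$ and all $y\in\cH_E(K)$. On $\cH_E(H)$, the map $\gamma_H$ is the identity.
\end{lem}

\begin{proof}
Consider a wedge of circles labelled by the Hamiltonians involved. A map from a punctured sphere to this wedge pulls back a flat Hamiltonian connection. Flat connections define operations that do not increase action. A path of flat connections and complex structures, fixed on the ends, defines a homotopy with the same property. The perturbations needed for regularity have arbitrarily small curvature, which is absorbed in the limit over $K>H$.

Define $\gamma_H$ by the cylinder that drags the base point along the loop $H$. The two sides of the first identity come from pairs of pants that are diffeomorphic relative to the ends, with homotopic maps to the wedge. If $K=H$, a Dehn twist identifies the cylinder defining $\gamma_H$ with the one carrying the connection $H\,dt$. Its complex structure can be deformed to the standard one, so the operation is the identity.
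\end{proof}

\begin{cor}\label{cor:frobenius}
For even classes the following hold.
\begin{enumerate}
\item If $x_1,\dots,x_m\in\cH_E(H)$, then $(\sum x_i)^p=\sum x_i^p$.
\item If $x\in\cH_{pE}(H)$, $w\in\cH_{pE}(F)$, and $xw$ reduces to zero in $\cH_E(HF)$, then $x^pw^p=0$ in $\cH_{pE}(H^pF^p)$.
\end{enumerate}
\end{cor}

\begin{proof}
The $x_i$ commute by Lemma \ref{lem:crossed}, which gives (1). For (2), we have
\[
x^pw^p=x^{p-1}(xw)w^{p-1}=\gamma_{H^{p-1}}(xw)\,x^{p-1}w^{p-1}=\dots=\gamma_{H^{p-1}}(xw)\cdots\gamma_H(xw)\,(xw).
\]
Each of these $p$ factors reduces to zero in $\cH_E$, so it has a representative of action less than $-E$. Their product has action less than $-pE$.
\end{proof}

\subsection{Reminders on bar lengths}
Suppose $\Fix(\phi)$ is finite, and let $N(\phi)$ be the total dimension of the local Floer homology groups of its points. There is a complex $(C(\phi),d)$ of free $\Lambda_0$-modules of rank $N(\phi)$, whose homology is
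\[
\Lambda_0^{\,B}\oplus\bigoplus_{i=1}^m\Lambda_0/T^{\beta_i},\qquad B=\dim H_*(M;\bF),\quad N(\phi)=B+2m,\quad\beta_i>0.
\]
The $\beta_i=\beta_i(\phi)$ are the \textbf{bar lengths} of $\phi$. Those of a $C^2$-small non-degenerate perturbation are close to these, apart from extra ones close to zero. See \cite{Sh,AL}. Let $\beta_{\min}(\phi)$ be the smallest bar length, or $\infty$ if $m=0$. It is the least valuation of an entry of $d$.

Our only input from equivariant Floer theory is the following. It rests on the equivariant product of \cite{Se,ShZ}, and is the comparison used to prove the Smith inequality for bar lengths in \cite{Sh}. For the semipositive case see \cite{Su} and the proof of \cite[Theorem 5.3]{AL}.

\begin{fact}\label{fact:tate}
Suppose $\Fix(\phi^p)$ is finite, and let $\eta>0$. Extend the ground field to $\bF((t))$. Then $C(\phi^p)\oplus C(\phi^p)$ carries a Tate differential. It is a power series in $t$, whose constant term is block triangular with diagonal blocks $\pm d$. Its homology has rank $2B$. Its bar lengths, listed in decreasing order and padded by zeros, agree up to $\eta$ with the numbers $p\beta_i(\phi)$, each taken twice.
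\end{fact}

The next consequence is close to the observation of \cite{CGG} on the shortest bar.

\begin{lem}\label{lem:shortest}
If $\Fix(\phi^p)$ is finite and $N(\phi^p)=N(\phi)$, then $\beta_{\min}(\phi^p)\ge p\beta_{\min}(\phi)$.
\end{lem}

\begin{proof}
The Tate complex has rank $2B+4m$, so its differential has rank $2m$. Hence all its elementary divisors are accounted for by Fact \ref{fact:tate}, and all its entries have valuation at least $p\beta_{\min}(\phi)-\eta$. The same is then true of $d$.
\end{proof}

\subsection{Local systems and covers}
A local system $V$ of $\bF$-vector spaces on $M$ defines groups $HF^{[a,b)}(H;V)$, by parallel transport along the path $v(\cdot,0)$ of a Floer cylinder $v$; compare \cite{OP}. If $M'$ is a tame cover with deck group $\Delta$, then $V=\bF[\Delta]$ gives the Floer homology of $H'$.

Pull-back to $M'$ sends an orbit to the sum of its lifts. It is multiplicative, because genus zero curves lift. Pull-back followed by push-forward is multiplication by $|\Delta|\neq0$, and the other composition is $\sum_{g\in\Delta}g$. In particular, $c(\alpha',H')=c(\alpha,H)$.

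Suppose that $H$ has finitely many contractible one-periodic orbits. The crossing energy estimate underlying local Floer homology \cite{GG10,He,Sh} gives a number $\hbar>0$ with the following property. For small perturbations of $H$, Floer and continuation cylinders of energy at most $\hbar$ stay in a tubular neighborhood of a single orbit. Since $V$ is trivial on that neighborhood,
\begin{equation}\label{eq:short}
HF^{[a,b)}(H;V)\cong HF^{[a,b)}(H)\otimes V\qquad\text{for }b-a\le\hbar,
\end{equation}
naturally in $V$. Cylinders in a cover project to cylinders in $M$, so the same $\hbar$ works for all covers. Thus $\beta_{\min}(\phi')\ge\hbar$ on every finite cover, where $\phi'$ is the time-one map of $H'$.

\section{The universal local system and localization}\label{sec:localization}

In this section we prove Theorem \ref{thm:abstract}. Let $\Gamma$ be the quotient of $\pi_1(M)$ by the intersection of the subgroups corresponding to tame covers. We call $\bF[\Gamma]$ the \textbf{universal local system}. In a finite action window, a chain with these coefficients is a finite sum of orbits in the cover with deck group $\Gamma$.

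\subsection{Lifting classes}
Replace $\phi$ by $\phi^{p^{j}}$ for some large $j$. We may then assume that $\Fix(\phi^k)=\Fix(\phi)$ for every power $k$ of $p$, and that no eigenvalue of $d\phi$ at these points is a non-trivial root of unity of $p$-power order. By \cite[Theorem 1.1]{GG10}, the dimensions of the local Floer homology groups do not change under such iterations. So $N((\phi')^k)=N(\phi')$ on every tame cover. Let $H$ generate $\phi$.

\begin{prop}\label{prop:lifting}
There is $\epsilon>0$ such that the following hold for every power $k$ of $p$, whenever $a<a_1<b\le a+\epsilon k$.
\begin{enumerate}
\item On every tame cover, $HF^{[a,b)}((H')^k)\to HF^{[a_1,b)}((H')^k)$ is surjective.
\item The push-forward $HF^{[a,b)}(H^k;\bF[\Gamma])\to HF^{[a,b)}(H^k)$ is surjective.
\end{enumerate}
\end{prop}

\begin{proof}
Take $\epsilon=\hbar/2$. By Lemma \ref{lem:shortest}, $\beta_{\min}((\phi')^k)\ge2\epsilon k$ on every tame cover.

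For (1) we show that the connecting map to $HF^{[a,a_1)}$ vanishes. Given $\eta>0$, let $K$ be a very small non-degenerate perturbation of $(H')^k+2\eta$. Its bar lengths are either less than $\eta$ or greater than $\epsilon k$. By \cite{UZ}, $CF(K)$ is a filtered direct sum of elementary complexes, and only the short bars contribute to the connecting map. So the image of that map consists of boundaries of chains of action less than $a_1+\eta$. These classes vanish after continuation to $K-\eta$, which is still greater than $(H')^k$. Such $K$ are cofinal, and (1) follows.

For (2), let $\hbar_k$ be the constant in \eqref{eq:short} for $H^k$. If $b-a\le\hbar_k$, the claim follows from \eqref{eq:short}. Otherwise put $a_1=a+\hbar_k$ and consider the connecting map
\[
HF^{[a_1,b)}(H^k;\bF[\Gamma])\to HF^{[a,a_1)}(H^k)\otimes\bF[\Gamma].
\]
By (1), it vanishes after composition with $\bF[\Gamma]\to\bF[\Delta]$ for every tame cover. Each finite subset of $\Gamma$ injects into some $\Delta$, so the connecting map itself vanishes. Hence every twisted class in the window $[a_1,b)$ extends to $[a,b)$. Push-forward is surjective in $[a,a_1)$ by \eqref{eq:short}, and in $[a_1,b)$ by induction on the length. By the exact sequences, it is surjective in $[a,b)$.
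\end{proof}

We now fix a scale. Let $\zeta(H)=\lim c(e,H^k)/k=\inf c(e,H^k)/k$. Choose a power $k_0$ of $p$ with
\[
c(e,H^{k_0})-k_0\zeta(H)<(1-\theta)\delta,\qquad\text{where }\delta=\epsilon k_0/p.
\]
Replace $H$ by $H^{k_0}$ plus a suitable function of time. Then
\begin{equation}\label{eq:normalize}
c(e,H)<0,\qquad \zeta(H)>-(1-\theta)\delta,
\end{equation}
and Proposition \ref{prop:lifting} holds for $H^k$ in windows of length at most $p\delta k$.

Choose an even class $u\in HF^{<0}(H)$ representing $e$. By Proposition \ref{prop:lifting}(2), its image in $\cH_{p\delta}(H)$ lifts to an even class $\tilde x\in\cH_{p\delta}(H;\bF[\Gamma])$. On each tame cover, $\tilde x$ pushes forward to a class $x$ with
\begin{equation}\label{eq:partition}
u'=\sum_{g\in\Delta}gx\qquad\text{in }\cH_{p\delta}(H').
\end{equation}

\subsection{Lowering the action by a geometric deformation}
The next lemma plays the role of Fukaya's trick in \cite{Ka}. On a class with finite support, the flow of a function acts like multiplication by a power of $T$.

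\begin{lem}\label{lem:lower}
There is $R>0$ with the following property. Let $M'$ be a tame cover, and let $F:M'\to(-\infty,0)$ satisfy $F<-\delta$ on some ball of radius $R$. Let $w\in HF^{<0}(F)$ be the image of the unit under monotone continuation from the constant $\max F$. Then $(gx)w=0$ in $\cH_\delta(H'F)$ for some $g\in\Delta$.
\end{lem}

\begin{proof}
Represent $\tilde x$ by a finite chain of orbits of the lift of a non-degenerate $K>H$. Let $R_0$ bound the distance from their initial points to a lifted base point. Let $\rho$ be the constant of Lemma \ref{lem:propagation} for $K$ and energy $\delta$, and put $R=R_0+\rho+1+\operatorname{diam}M$. These numbers do not depend on $M'$. After applying a deck transformation, we may assume that $F<-\delta$ near the closed ball $U\subset M'$ of radius $R_0+\rho$ about the base point.

Parametrize time so that $H'F=H'+\chi(t)F$, where $\chi\ge0$, $\int\chi=1$, and $H_t=0$ on the support of $\chi$. Multiplication by $w$ is then the monotone continuation map from $H'$ to $H'F$. Choose a non-degenerate $L$ with $H'F<L<K'$, such that on $U$ the difference $K'-L$ is a function of $t$ alone, with integral at least $\delta$. Choose a monotone homotopy from $K'$ to $L$ that differs from $K'$ on $U$ by a function of $(s,t)$. Regularity can be achieved outside $U$, since solutions contained in $U$ are Floer cylinders of $K'$.

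Suppose that a continuation cylinder joins a term of $x$ to a term of action at least $-\delta$. Its energy is at most $\delta$, so it stays in $U$ by Lemma \ref{lem:propagation}. It is therefore a Floer cylinder of $K'$, and its output has negative $K'$-action. The $L$-action of the output is then less than $-\delta$, a contradiction.
\end{proof}

\subsection{Passing to all scales}

\begin{proof}[Proof of Theorem \ref{thm:abstract}]
Take $R$ from Lemma \ref{lem:lower}. By subadditivity, $\lim_{s\to\infty} c(e',sG)/s\le c(e',G)$, and this limit is positively homogeneous in $G$. So it suffices to assume $E=\delta$ and to show that the limit is at least $\theta\delta$.

Fix $\eta>0$. Apply Lemma \ref{lem:lower} to $-G-\eta$ and translate by deck transformations. For each $g\in\Delta$ we obtain a translate $F_g$ of $-G-\eta$ and a class $w_g\in HF^{<0}(F_g)$ representing the unit, with $(gx)w_g=0$ in $\cH_\delta$.

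We claim that for every power $k$ of $p$ there are even classes $x_{g,k}\in\cH_{p\delta k}((H')^k)$ such that
\begin{equation}\label{eq:induction}
\sum_gx_{g,k}=(u')^k\ \text{ in }\cH_{p\delta k},\qquad x_{g,k}\,w_g^k=0\ \text{ in }\cH_{\delta k}.
\end{equation}
For $k=1$ take $x_{g,1}=gx$ and use \eqref{eq:partition}. Given \eqref{eq:induction} for $k$, Corollary \ref{cor:frobenius} yields
\[
\sum_gx_{g,k}^p=(u')^{pk}\quad\text{and}\quad x_{g,k}^p\,w_g^{pk}=0\qquad\text{in }\cH_{p\delta k}.
\]
For $g\ne1$, use Proposition \ref{prop:lifting}(1) to lift $x_{g,k}^p$ to a class $x_{g,pk}\in\cH_{p^2\delta k}((H')^{pk})$. Set $x_{1,pk}=(u')^{pk}-\sum_{g\neq1}x_{g,pk}$, which is a lift of $x_{1,k}^p$. These classes satisfy \eqref{eq:induction} for $pk$, proving the claim.

Now let $C>c(e',kG)+k\eta$. Since $e'$ is deck invariant, $T^Ce'$ is represented by a class $\bar w_g\in HF^{<0}(F_g^{-k})$ for every $g$. The group $HF^{<0}(0)$ injects into $QH(M')$, so $w_g^k\bar w_g=T^Ce'$ in that group. Multiply the second equation of \eqref{eq:induction} by $\bar w_g$ and sum over $g$. We find
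\[
(u')^k\cdot T^Ce'=0\qquad\text{in }\cH_{\delta k}((H')^k).
\]
The left side is the reduction of a class in $HF^{<0}((H')^k)$ that represents $T^Ce'$. That class therefore comes from $HF^{<-\delta k}$, which means $c(e',(H')^k)\le C-\delta k$. With \eqref{eq:normalize}, we obtain
\[
-(1-\theta)\delta k<c(e,H^k)=c(e',(H')^k)\le c(e',kG)+k\eta-\delta k.
\]
Divide by $k$, let $k\to\infty$, and then let $\eta\to0$.
\end{proof}

\section{Ruled four-manifolds, collars and rational caps}\label{sec:ruled}

Let $M$ be irrational ruled. An embedded symplectic sphere of square zero in a closed symplectic four-manifold is a fiber of a Lefschetz fibration, whose fibers are holomorphic for a generic $J$ and whose singular fibers consist of two exceptional spheres \cite{Mc90,We}. Let $M\to\Sigma$ be such a fibration. Then $\pi_1(M)=\pi_1(\Sigma)$, and finite covers of $M$ are fibered in the same way.

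Scale $\omega$ so that the fiber class $f$ has area $1$. Denote the components of the singular fibers by $D_i$ and $f-D_i$, and their areas by $a_i$ and $1-a_i$. The class
\[
\sigma=\pt+T^{1/2}f
\]
makes sense in any of these fibrations, and in any subset containing a fiber. It has $\nu(\sigma)=0$.

\subsection{The idempotent}

\begin{lem}\label{lem:idempotent}
There is an even idempotent $e\in QH(M)$ such that, on every tame cover, $e'$ and $\sigma$ form a basis of $e'QH_{ev}(M')$. Moreover, $\sigma^2=0$.
\end{lem}

\begin{proof}
As $p$ is odd, there is $Z\in H_2(M;\bF)$ with $\langle Z,f\rangle=1$ and $\langle Z,D_i\rangle=\langle Z,Z\rangle=0$. The classes $\pt,f,D_i,Z,1$ form a basis of $QH_{ev}(M)$. Since $\Sigma$ is aspherical, holomorphic spheres lie in fibers. The only contributions to the quantum product come from the exceptional spheres and from the unique fiber through a point. They give $f^2=f\,\pt=\pt^2=0$, and
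\[
Zf=\pt,\qquad Z\,\pt=Tf,\qquad ZD_i=T^{1-a_i}(f-D_i),\qquad Z^2=T+\sum_iT^{1-a_i}(f-D_i).
\]
Thus $\sigma^2=0$ and $Z\sigma=T^{1/2}\sigma$. Multiplication by $Z$ is block triangular. Its eigenvalues are $\pm T^{1/2}$, each twice, and the numbers $-T^{1-a_i}$. So the generalized eigenspace of $T^{1/2}$ has dimension two. It is a direct factor of the algebra $QH_{ev}(M)$; let $e$ be its unit. The idempotent $e$ and the nilpotent $\sigma$ form a basis of it.

On a tame cover, $Z'$ satisfies the conditions imposed on $Z$. Pull-back is a unital ring homomorphism, so $Z'-T^{1/2}$ is nilpotent on the factor cut out by $e'$ and invertible on the complementary factor. Hence the same computation applies to $e'$.
\end{proof}

\subsection{Long collars}
Let $S^1=\bR/\bZ$, and equip $C_A=[0,A]\times S^1\times S^2$ with the form $dr\wedge dy+\omega_{S^2}$. Let $\widetilde M\to\widetilde\Sigma$ be the fibration of the universal cover.

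\begin{lem}\label{lem:collar}
Every compact subset of $\widetilde M$ lies in the interior of a compact domain $W$ with the following properties. The domain $W$ is isotopic to the preimage of a closed disc. For every $A>0$ it has an exterior collar symplectomorphic to $C_A$, whose spheres have class $f$. The germ of this collar along $\partial W=\{r=0\}$ is independent of $A$.
\end{lem}

\begin{proof}
Choose a closed disc in $\widetilde\Sigma$ whose interior contains the image of the compact set, and whose boundary contains no critical value. A thin essential annulus in $\Sigma$, disjoint from the critical values, lifts to a properly embedded strip. Take a half of this strip that misses the disc, and join it to the disc by a band. Together with a thin collar of the disc, this gives an embedding of
\[
Q=\big([0,1]\times S^1\big)\cup\big([0,\infty)\times I\big)
\]
into the set of regular values. Here $I\subset S^1$ is an interval, and the coordinates are $(x,y)$. The circle $x=0$ is the boundary of the disc, and for large $x$ the shift $x\mapsto x+1$ is a deck transformation.

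Trivialize the symplectic $S^2$-bundle over $x=0$. There $\omega=\omega_{S^2}+dh\wedge dy$ for some function $h$ on $S^1\times S^2$. Extend the trivialization over $Q$ by symplectic parallel transport in the $x$ direction. With a suitable orientation of $y$, we get $\iota_{\partial_x}\omega=q\,dy$ with $q>0$. By periodicity, $q\ge3b$ for some $b>0$. Put $r=h+\int_0^xq\,dx$. The closed forms $\omega$ and $\omega_{S^2}+dr\wedge dy$ agree on $x=0$ and have the same contraction with $\partial_x$, so they are equal. Hence the preimage of $Q$ is symplectomorphic to a subset of $\bR\times S^1\times S^2$ containing
\[
\{h\le r\le h+3b\}\cup\{r\ge h,\ y\in I\}.
\]

Choose a function $g\ge h+b$ on $S^1\times S^2$, equal to $h+b$ for $y\notin I$, such that the isotopy $\psi_y$ of $S^2$ generated by $-g(y,\cdot)$ is a loop. This is possible because $g$ can be chosen freely over $I$, and adding a function of $y$ does not change the isotopy. With the convention $\iota_{X_H}\omega=-dH$, the map
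\[
(r,y,z)\mapsto\big(r+g(y,\psi_y(z)),\,y,\,\psi_y(z)\big)
\]
is symplectic. It embeds $\Omega\times S^2$ in the subset above, where $\Omega=\{0\le r\le b\}\cup\{r\ge0,\ y\in I\}$. Let $W$ be the compact domain bounded by the graph $r=g$. The surface $\Omega$ has infinite area, so it contains an annulus of any area adjacent to $r=0$.
\end{proof}

\subsection{Counting sections in a rational cap}
Let $P$ be a pair of pants of area $A+1$. Glue three copies of $W$ to $P\times S^2$, using the product collars, to get a closed simply connected symplectic manifold $X_A$. Each copy of $W$ has a collar $C_A$ in $X_A$; these three collars are allowed to overlap. The $X_A$ form a deformation of $X_0$, with $\omega_A(B)=\omega_0(B)+A\,(B\cdot f)$.

\begin{prop}\label{prop:count}
There is a constant $C$, depending only on $W$, such that $\nu(\sigma^3)\ge-A-C$ in $QH(X_A)$ for all large $A$.
\end{prop}

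\begin{proof}
By deformation invariance and positivity of intersections,
\[
\langle\sigma^2,\sigma\rangle=\sum_{d\ge0}T^{dA}\lambda_d,\qquad \lambda_d=\sum_{B\cdot f=d}GW_B(\sigma,\sigma,\sigma)\,T^{\omega_0(B)}\in\Lambda_0.
\]
A curve with $B\cdot f=0$ cannot meet three different fibers, so $\lambda_0=0$. It suffices to show that $\lambda_1\ne0$.

The manifold $X_0$ is a Lefschetz fibration over $S^2$ with fiber class $f$. In this proof, $D_i$ and $a_i$ refer to that fibration. Choose an integral class $S$ with $S\cdot f=1$ and $S\cdot D_i=0$. A class contributing to $\lambda_1$ meets both $D_i$ and $f-D_i$ non-negatively. So it has the form
\[
B=S+jf-\sum_{i\in I}D_i,\qquad\text{with}\quad c_1(B)=B^2+2,\quad B^2=S^2+2j-|I|.
\]
By dimension, the invariant with $k$ point insertions and $3-k$ fiber insertions vanishes unless $k=B^2+1$.

If $k=B^2+1$, the invariant equals $1$. To see this, blow down in each singular fiber the component that pairs trivially with $B$. Up to deformation, $B$ becomes a section class of square at least $-1$ in $S^2\times S^2$ or in the first Hirzebruch surface, and it is represented by a holomorphic section. The blow-ups can be deformed to small ones away from this section. Finally, the class of an embedded symplectic sphere of square $k-1\geq-1$ contains exactly one sphere through $k$ generic points, counted positively \cite{Mc90,We}.

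Substituting $j=(k-1-S^2+|I|)/2$, the contribution of $B$ to $\lambda_1$ is
\[
\binom3kT^{(3-k)/2+\omega_0(B)}=\binom3kT^{1+\omega_0(S)-S^2/2}\prod_{i\in I}T^{1/2-a_i}.
\]
For fixed $I$, the number $k$ runs over the elements of $\{0,1,2,3\}$ of one parity, and the binomial coefficients add up to $4$. Therefore
\begin{equation}\label{eq:product}
\lambda_1=4\,T^{1+\omega_0(S)-S^2/2}\prod_i\big(1+T^{1/2-a_i}\big),
\end{equation}
which is non-zero because $p$ is odd.
\end{proof}

\begin{rk}
The sign in $\sigma$ matters. For $\pt-T^{1/2}f$, the factors in \eqref{eq:product} become $1-T^{1/2-a_i}$. They vanish when a blow-up has half the area of the fiber.
\end{rk}

\section{Transplanting spectral invariants}\label{sec:transplant}

\subsection{Locality across a long collar}
The following lemma is related to the locality results of \cite{HLS,GT} for aspherical manifolds. Its proof uses a version of the integrated maximum principle of \cite{AS}.

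\begin{lem}\label{lem:transplant}
Let $Y_1,Y_2$ be closed symplectic four-manifolds containing $W\cup C_A$, and suppose that $H_*(W;\bF)\to H_*(Y_1;\bF)$ is injective. Let $G$ be supported in the interior of $W$, with $0\le G\le E<A$. Then
\[
c_{Y_2}(\sigma,-G)\le c_{Y_1}(\sigma,-G).
\]
\end{lem}

\begin{proof}
Choose almost complex structures and positive Morse functions $h$ on $Y_1$ and $Y_2$ that agree on $W\cup C_A$. On the collar, require that $J$ is a product with $J\partial_r=\partial_y$, and that $h=r+1$. For small $\epsilon>0$ put $\eta=2\epsilon\max h$. Choose a non-degenerate $L$, the same on both copies of $W$ and equal to $\epsilon h$ outside $W$, with
\[
-G<L\le\min\{\epsilon h,\,-G+\eta\}.
\]
Regularity can be achieved by perturbations off the collar, since the only simple curves contained in the collar are its spheres, which are regular. For small $\epsilon$, the Floer complex of $\epsilon h$ in a bounded window is the Morse complex, and this identification agrees with the PSS map \cite{HS,PSS}.

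\emph{Confinement.} Let $v$ be a Floer cylinder for $\epsilon h$ or $L$, or a monotone continuation cylinder from $\epsilon h$ to $L$. Suppose that its energy is at most $E$, and take $\epsilon$ so small that $E<(1-\epsilon)A$. Over the collar, the components $(r,y)$ of $v$ satisfy
\[
dy-\epsilon\,dt=r_s\,dt-r_t\,ds.
\]
For a regular value $r_0\in(0,A)$, let $S_{r_0}$ be the preimage under $v$ of $W\cup C_{r_0}$. Integration over its boundary gives
\[
\int_{\partial S_{r_0}}|\nabla r|=n-\epsilon m,\qquad n=\int_{\partial S_{r_0}}dy\in\bZ,\quad m=\int_{\partial S_{r_0}}dt.
\]
By Stokes' theorem, $n$ and $m$ do not depend on $r_0$. By the coarea formula, the energy of $v$ is at least $\int|\nabla r|^2=A(n-\epsilon m)$. Hence
\[
0\le n-\epsilon m<1-\epsilon.
\]
If the input lies in $W$ and the output does not, then $m=1$, which is impossible. If both ends lie on the same side of the collar, then $m=0$. This forces $n=0$, so $v$ does not enter the collar.

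Now fix a window of length $E$, and let $\mathcal C$ denote the Floer complex in it. We have shown that the orbits in $W$ span a subcomplex $\mathcal C_W$. This subcomplex, and the continuation map $\kappa:\mathcal C_W(\epsilon h)\to \mathcal C_W(L)$, are the same for $Y_1$ and $Y_2$. On $\mathcal C/\mathcal C_W$ the continuation map is the identity.

\emph{Comparison.} Let $a>c_{Y_1}(\sigma,-G)$ and $b=a+E$. Then $b>0$ by \eqref{eq:bounds}. On $Y_1$, the natural map $HF^{<a}(-G)\to HF^{<b}(-G)$ factors through $HF^{<b}(0)$, which injects into $QH(Y_1)$. So the continuation of $\sigma\in HF^{<b}(0)$ comes from $HF^{<a}(-G)$, and vanishes in $HF^{[a,b)}(-G)$.

Represent $\sigma$ by a Morse cycle in $W$. For small $\epsilon$, it follows that $\kappa(\sigma)=0$ in $H_*(\mathcal C(L))$, in the window $[a,b)$. By the exact sequences of the pairs $(\mathcal C,\mathcal C_W)$, there is a class $\beta\in H_*(\mathcal C(\epsilon h)/\mathcal C_W(\epsilon h))$ such that
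\[
\kappa(\sigma-\partial\beta)=0\quad\text{in }H_*(\mathcal C_W(L)).
\]
The map to the window $[a+\eta,b+\eta)$ kills $\partial\beta$. Indeed, it factors through the Morse complex filtered by $\nu$ alone. There the connecting map is induced by $H_*(Y_1,W;\bF)\to H_*(W;\bF)$, which is zero by hypothesis.

Thus $\kappa(\sigma)$ vanishes in $H_*(\mathcal C_W(L))$ in the window $[a+\eta,b+\eta)$. This statement is the same on $Y_2$, where it gives $c_{Y_2}(\sigma,-G)\le c_{Y_2}(\sigma,L)\le a+\eta$. Let $\epsilon\to0$.
\end{proof}

\subsection{Proofs of the main results}

\begin{proof}[Proof of Theorem \ref{thm:light}]
Take $e$ from Lemma \ref{lem:idempotent}. Given $R$, choose $W$ as in Lemma \ref{lem:collar}, containing a closed ball of radius $R$ in its interior. Let $E$ be large and $A=E+1$. Choose $G$ supported in the interior of $W$, with $0\le G\le E$, and equal to $E$ on the ball. Below, $C$ denotes constants that depend only on $M$ and $W$.

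The group $\pi_1(\Sigma)$ is residually a finite $2$-group, since it is residually free \cite{Ba}. So there is a tame cover $M'$ into which $W\cup C_A$ embeds, and in which $W$ has twenty disjoint deck translates. We may also assume that the disc corresponding to $W$ embeds in the base of $M'$. Then $H_*(W;\bF)$ injects into $H_*(M';\bF)$, because it has a basis consisting of $\pt$, $f$ and some of the $D_i$. Note that $\nu(e')\le\nu(e)$ on every cover.

Suppose that $c(e',G)\ge\frac{19}{20}E$. We first deduce that
\begin{equation}\label{eq:sigma}
c_{M'}(\sigma,-G)\le-\tfrac9{10}E+C.
\end{equation}
By \eqref{eq:duality}, there is an even class $\beta$ with $\langle e',\beta\rangle=1$ and $c(\beta,-G)\le-\frac{19}{20}E+1$. Write $\xi=e'\beta=\mu\sigma+\lambda e'$. Then $c(\xi,-G)\le-\frac{19}{20}E+C$.

The class $\xi$ is deck invariant, so the same bound holds for each of the twenty translates of $G$. These have disjoint supports, and their sum is at most $E$. By \eqref{eq:bounds} and \eqref{eq:triangle},
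\[
\nu(\xi^{20})-E\le-19E+C.
\]
Since $\xi\sigma=\lambda\sigma$, we have $\langle\xi^{20},\sigma\rangle=\lambda^{20}$. Hence $\nu(\lambda)\le-\frac9{10}E+C$. Moreover $1=\langle\xi,1\rangle=\mu+\lambda\langle e',1\rangle$, so $\nu(\mu)=0$ for large $E$. Now \eqref{eq:sigma} follows from $\mu\sigma=\xi-\lambda e'$ and $c(e',-G)\le\nu(e)$.

Let $G_1,G_2,G_3$ be the three copies of $G$ in $X_A$. By Lemma \ref{lem:transplant}, each $c_{X_A}(\sigma,-G_i)$ satisfies the bound \eqref{eq:sigma}. Their supports are disjoint, so Proposition \ref{prop:count} gives
\[
-A-C-E\le\nu(\sigma^3)-E\le c_{X_A}\big(\sigma^3,-G_1-G_2-G_3\big)\le-\tfrac{27}{10}E+C.
\]
As $A=E+1$, this is false for large $E$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
If the theorem failed for $M$, then Assumption \ref{assump} would hold. Theorem \ref{thm:abstract} with $\theta=\frac{19}{20}$ would then contradict Theorem \ref{thm:light}.

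For $M\times N$, use the product metric, the idempotent $e\otimes1$, the tame covers $M'\times N$, and the pull-back of $G$. The product formula for spectral invariants \cite{EP09} gives $c(e'\otimes1,G)\le c(e',G)$, and we reach the same contradiction.
\end{proof}

\appendix
\section{Floer cylinders of bounded energy in covers}\label{sec:appendix}

\begin{lem}\label{lem:propagation}
Let $K$ be a Hamiltonian on $M$ all of whose one-periodic orbits are non-degenerate, and let $E>0$. There is $\rho>0$ with the following property. Let $M'$ be any cover, $z$ a one-periodic orbit of $K'$, and $U$ the open ball of radius $\rho$ about $z(0)$. Suppose that $v:\bR\times S^1\to M'$ converges to $z$ as $s\to-\infty$, and that on $v^{-1}(U)$ it solves Floer's equation for $K'$ with energy at most $E$. Then $v$ is contained in $U$.
\end{lem}

\begin{proof}
Put $S_n=[n-1,n+2]\times S^1$. Over $U$, the graph of $v$ is holomorphic for an almost complex structure tamed by $\omega-d(K'dt)+ds\wedge dt$. These structures are pulled back from $\bR\times S^1\times M$, so their geometry is bounded independently of the cover. The part of the graph over $[n-2,n+3]\times S^1$ that lies over $U$ has area at most $E+5$. By the monotonicity lemma there is a constant $C_1$ with the following property. If some point of $v(S_n)$ is farther than $C_1+1$ from the complement of $U$, then all of $v(S_n)$ lies within $C_1$ of that point.

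Choose disjoint closed balls, of diameter at most $1$ and evenly covered, around the finitely many fixed points of the time-one map of $K$. By compactness there is $\hbar_1>0$ such that, if $v(S_n)\subset U$ and the energy on $S_n$ is less than $\hbar_1$, then $v([n,n+1]\times\{0\})$ projects into one of these balls. Call such $n$ good. Along a run of consecutive good integers, $v(\cdot,0)$ stays in a single lifted ball.

As long as $v$ remains in $U$, at most $3E/\hbar_1$ integers are not good, and each of them moves $v(n,0)$ by at most $C_1$. Take $\rho=(3E/\hbar_1+3)(C_1+1)$. Induction on $n$, starting near $-\infty$, shows that $v(n,0)$ stays within $(3E/\hbar_1+1)(C_1+1)$ of $z(0)$, and hence that $v(S_n)\subset U$ for all $n$.
\end{proof}

\end{document}
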